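# Does the Grosse–Wulkenhaar model escape triviality?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the real self-dual $\varphi^4$ model on four-dimensional Moyal space directly from its matrix integral, without expanding in the coupling or in the genus. Although its beta function vanishes to all orders, we prove that it is trivial for $\lambda>1/\pi$: with polynomially bounded mass counterterms, every continuum limit is a white noise. Its Landau scale has an essential singularity as $\lambda\downarrow1/\pi$, whose constant we compute. For $0<\lambda\le1/\pi$, at fixed noncommutativity and with the planar mass counterterm, we prove that the wave-function exponent is exactly $\arcsin(\pi\lambda)/\pi$.

**Contents.** Introduction · 1. The model · 2. The divergent planar sector · 3. Pfaffians · 4. Beyond the planar sector · 5. Gaussian limits · 6. Ultraviolet behaviour

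## Introduction

The scalar $\varphi^4$ theory is trivial in dimension four [ADC]. One way to avoid this fate is to give up locality, as in tensor field theories and in the model of Grosse and Wulkenhaar on Moyal space. The latter is renormalizable to all orders [GW05], and at its self-dual point its beta function vanishes to all orders [DGMR]. Perturbation theory thus shows no Landau pole, and the model is conjectured to exist non-perturbatively [SWW].

Much is known about its formal genus expansion. The planar two-point function obeys a closed equation, and a change of behaviour at $\lambda=1/\pi$ was noticed numerically in [GW14]. Grosse, Hock and Wulkenhaar solved this equation [GHW19, GHW20], with a formula valid for all $\lambda>-1/\pi$ in which the exponent $\arcsin(\pi\lambda)/\pi$ appears. An all-genus solution is proposed in [HLW]. The genus expansion is however not expected to converge, and the constructive results of [Wan, SWW] concern dimension two. These works leave two questions open. Does the actual integral escape triviality at every coupling? Does it have the planar exponent?

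We answer both. Our treatment of the divergent sector resembles that of Rivasseau and Vignes-Tourneret for the tensor theory $T^4_5$ [RVT]. They sum the divergent sector through its closed equations, treat the result as a holomorphic function, and read the renormalization group flow from it. Here the divergent sector is planar instead of melonic, and its sum is a conformal map. The flow has two fixed points, which merge at $\lambda=1/\pi$ into a parabolic one. Our main work is to prove that the image of this conformal map, seen as a region of phase space, controls the full integral. We obtain the following.

- For $\lambda>1/\pi$, the normalized field converges to white noise (Theorem 6.1).
- As $\lambda\downarrow1/\pi$, the largest possible ratio of the matrix cutoff to the mass scale is $\exp\big((\pi^2+o(1))/\sqrt{8(\pi\lambda-1)}\big)$ (Theorem 6.2). This is the type of singularity predicted for colliding fixed points in [KLSS].
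- For $\lambda\le1/\pi$ and the planar counterterm, the wave-function constant must be $\Lambda^{\arcsin(\pi\lambda)/\pi+o(1)}$ (Theorem 6.3).

Section 1 defines the model and Section 2 analyses its planar sector. Section 3 builds on the Pfaffian formula of Borot and Wulkenhaar [BW]. Section 4 compares the integral with its planar sector. It combines an obstacle problem with Hörmander's estimate, as is customary for normal matrices [AHM], and uses a positive commutator in the spirit of Mourre. Section 5 returns to the field by Stein's method, and Section 6 concludes.

Throughout, the matrix size is even and the mass counterterm is polynomially bounded. For $\lambda\le1/\pi$ we determine exponents; we do not construct a limiting measure.

## 1. The model

### 1.1 The bare model

The matrix basis of Moyal space is an orthogonal basis of $L^2(\mathbb R^4)$ indexed by pairs $m,n\in\mathbb N^2$. We put $|m|=m_1+m_2+1$ and impose the cutoff $|m|\le\Lambda$. The field $\varphi$ is then a Hermitian matrix of size $N=\Lambda(\Lambda+1)/2$, which we assume even. With the normalization of $\lambda$ used in [GHW20], the action is
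$$V\operatorname{Tr}\Big[Z\Big(\frac{\mu_b^2}2+\frac{\operatorname{diag}|m|}{\sqrt V}\Big)\varphi^2+\frac{Z^2\lambda}4\varphi^4\Big],$$
where $V$ measures the noncommutativity. Setting $\Phi=Z^{1/2}(V\lambda/2)^{1/4}\varphi$ turns it, up to a constant, into
$$S(\Phi)=\operatorname{Tr}\big[E\Phi^2+\tfrac12(\Phi^2-R)^2\big],\qquad E_m=\kappa|m|,\quad\kappa=\sqrt{2/\lambda},\quad R=-\mu_b^2\sqrt{V/(2\lambda)}.$$
Expectations refer to the probability measure proportional to $e^{-S}d\Phi$. We assume $|R|\le\Lambda^{C_0}$ for an arbitrary fixed $C_0\ge2$, and put $\bar E=\kappa\sqrt{2N}\asymp\Lambda$.

Constants $c,C$ are independent of $\Lambda$ and $R$, and locally uniform in $\lambda>0$. A quantity is *negligible* if it is $O(\Lambda^{-k})$ for every $k$. An event is *overwhelming* if its complement has negligible probability. We write $X\prec Y$ if $\|X\|_{L^k}\le\Lambda^{o(1)}Y$ for every $k$.

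Restricting the partition function to the unit ball gives $\mathbb Ee^{S/2}\le e^{\Lambda^C}$. Hence $\|\Phi\|\prec\Lambda^C$, and $\|\Phi\|\le\Lambda^C$ on an overwhelming event.

### 1.2 Resolvents and spectral shift

Let $M=R-\Phi^2$. We denote by $r_k$ the eigenvalues of $\Phi$, ordered so that $t_k=R-r_k^2$ increases. We denote by $w_{mk}$ the squared modulus of the $m$-th component of the $k$-th eigenvector. For $y\notin\mathbb R$ and $\zeta^2=R-y$, put
$$G=(M-y)^{-1},\qquad H=2\Phi G,\qquad G_\pm=(\zeta\mp\Phi)^{-1}=\zeta G\pm\tfrac12H,\qquad\Theta=\operatorname{Tr}H.$$

**Definition 1.1 (Spectral shift).** Let $t'_1<\dots<t'_{N-1}$ be the eigenvalues of $M$ with row and column $m$ deleted, and let $t'_N=R$. Krein's spectral shift $\xi_m$ is the indicator function of $\bigcup_k(t_k,t'_k)$.

By Cramer's rule,
$$\zeta^2G_{mm}=\exp\int\frac{\xi_m(t)}{t-y}\,dt.\tag{1.1}$$

Let $f$ be the matrix unit at position $(n,m)$, and let $\mathcal D_{mn}$ be the derivative along the vector field $G_+fG_-$. Thus $\mathcal D_{mn}\Phi_{m'n'}=(G_+)_{m'n}(G_-)_{mn'}$.

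**Lemma 1.2 (Schwinger–Dyson equations).** Let $F$ be a polynomial in the entries of $\Phi$ and of its resolvents, and let $\bar e=(E_m+E_n)/2$. According as $F$ is odd or even under $\Phi\to-\Phi$,
$$\mathbb E\big[\big((\bar e-y)H-2\Phi-\Theta G\big)_{mn}F\big]=\mathbb E\,\mathcal D_{mn}F,\tag{1.2}$$
$$(E_m-E_n)\,\mathbb E[\zeta G_{mn}F]=\mathbb E\,\mathcal D_{mn}F.\tag{1.3}$$

*Proof.* The vector field has divergence $\Theta G_{mn}$, and $\mathcal D_{mn}\Phi^2=G_+f-fG_-$. Hence
$$\mathcal D_{mn}S=(E_m-y)(G_+)_{mn}-(E_n-y)(G_-)_{mn}-2\Phi_{mn}.$$
Integrate by parts and separate the parities. ∎

## 2. The divergent planar sector

### 2.1 The closed equation

The following is a cutoff form of the Fredholm equation of [GHW20]. We take it as a definition, so no formal argument enters our proofs.

**Definition 2.1 (Planar solution).** A planar solution consists of $a\in(0,1)$, $\beta\ge0$ and a positive function $h$ such that
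$$h=\beta+\lambda\mathcal K_ah,\qquad\mathcal K_ah(\sigma)=\int_a^1\frac{s-a}{s+a}\,\frac{h(s)}{s+\sigma}\,ds,\qquad(1-a)h(1)=\bar E.$$
We put $J(\sigma)=(\sigma-a)h(\sigma)$ and $\omega=\lambda J\mathbf 1_{[a,1]}$. For a real constant $R_0$,
$$J(\sigma)=R_0+\beta\sigma-\int\frac{\omega(s)}{s+\sigma}\,ds.\tag{2.1}$$
The *mass* of the solution is $\mu=-J(0)$. The solution is *attached* to $R$ if either $\beta>0$ and $R=R_0$, or $\beta=0$ and $R\ge R_0$.

Since $h$ decreases,
$$\mu=ah(0)\ge\frac a{1-a}\bar E,\qquad R_0+\mu=\int\frac{\omega(s)}s\,ds.\tag{2.2}$$

**Lemma 2.2.** If $\lambda\le1/\pi$, there is a unique planar solution for each $a$, and it depends continuously on $a$. If $\lambda>1/\pi$, solutions exist exactly for $a\ge a_c$, where $a_c=a_c(\lambda)>0$, and every real $R$ has an attached solution. Moreover
$$\log(1/a_c)\sim\frac{\pi^2}{\sqrt{2(\pi\lambda-1)}}\qquad(\lambda\downarrow1/\pi).$$

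*Proof.* Put $s=ae^v$ and $T=\log(1/a)$. Then $\mathcal K_a$ is similar to the operator on $L^2(0,T)$ with kernel
$$\frac{\sqrt{\tanh(v/2)\tanh(v'/2)}}{2\cosh((v-v')/2)}.$$
Its Perron eigenvalue $k(T)$ is continuous and strictly increasing, with $k(0)=0$.

The convolution kernel $1/(2\cosh(v/2))$ has symbol $\pi/\cosh\pi p$. For an even integrable kernel whose symbol has a unique maximum $A_0-A_1p^2+o(p^2)$, the top eigenvalue on an interval of length $T$ is $A_0-A_1\pi^2T^{-2}+o(T^{-2})$ [Wid]. Comparison with the intervals $(0,T)$ and $(\sqrt T,T)$ gives
$$k(T)=\pi\big(1-\tfrac12\pi^4T^{-2}+o(T^{-2})\big).$$
So the equation $\lambda k=1$ has a root exactly when $\lambda>1/\pi$. This defines $a_c$ and gives its asymptotics.

When $\lambda k<1$, the Neumann series gives the solution. Pairing the equation with the Perron vector excludes $\lambda k>1$ and forces $\beta=0$ at $a_c$. By compactness the normalized solutions tend to the Perron eigenfunction as $a\downarrow a_c$. Thus $R_0$ is continuous on $[a_c,1)$, and it tends to $-\infty$ as $a\to1$ by (2.2). ∎

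### 2.2 The RG flow

Put $\alpha=\frac1\pi\arcsin\min(\pi\lambda,1)$.

**Lemma 2.3.** Consider a sequence of planar solutions, with either $\lambda<1/\pi$ fixed or $\lambda\ge1/\pi$ arbitrary. If $a\ll\sigma_*\ll1$, then
$$h(\sigma_*\sigma)/h(\sigma_*)\to\sigma^{-\alpha}$$
locally uniformly on $\mathbb C\setminus\mathbb R_-$. In particular $\mu=\bar Ea^{1-\alpha+o(1)}$ as $a\to0$.

*Proof.* These normalized Stieltjes functions form a normal family. Let $h_\infty$ be a limit point.

If $\lambda\ge1/\pi$, Fatou's lemma gives $\pi h_\infty(\sigma)\ge\int_0^\infty h_\infty(s)(s+\sigma)^{-1}ds$. So $\sqrt\sigma\,h_\infty$, as a function of $\log\sigma$, is positive and superharmonic for a symmetric walk of finite variance. By recurrence it is constant.

If $\lambda<1/\pi$, consider the multiplicative walk with step law $\lambda v^{-\alpha}(1+v)^{-1}dv$. This has total mass $1$, and $\mathbb Ev^{-\epsilon}<1$ for small $\epsilon>0$. Kill the walk with probability $\min(1,2a/(s+a))$ when it lands at $s\le1$, and stop it above $1$. The probability of jumping from $\sigma\le1$ directly above $1$ is comparable to $\sigma^\alpha$.

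The Neumann series therefore shows that $\sigma^\alpha h(\sigma)/\beta$ is comparable to the survival probability. This tends to $1$ as $\sigma/a\to\infty$, because $\mathbb Ev^{-\epsilon}<1$. By dominated convergence, $\sigma^\alpha h_\infty$ is bounded and harmonic for the unkilled walk. Bounded continuous harmonic functions of a walk on $\mathbb R$ with positive step density are constant [CD].

The last assertion follows by integrating $h'/h$ from $a$ to $1$, since $h(a)\le h(0)\le2h(a)$. ∎

**Remark.** Here is a heuristic reading, not used below. Expanding the symbol to second order gives $g'=-g^2-2(\pi\lambda-1)/\pi^2$ for $g=\frac12+\sigma h'/h$, with time $\log\sigma$. At $\lambda=1/\pi$ this is the parabolic quadratic flow of [RVT]. Above that value, $\log(1/a_c)$ is the time needed to pass between two complex fixed points.

### 2.3 The planar domain

From now on we fix a planar solution attached to $R$. For $\sigma>0$ write $J(i\sigma)=X+iY$, so that
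$$X=R_0-\int\frac{s\,\omega}{s^2+\sigma^2}\,ds,\qquad Y=\beta\sigma+\int\frac{\sigma\,\omega}{s^2+\sigma^2}\,ds.$$
As $X$ increases from $-\mu$ to $R_0$, we may write $Y=\rho(X)$. We put $\rho(x)=\infty$ for $x>R$, and also for $x=R$ if $\beta>0$. We put $\rho=0$ elsewhere. The *planar domain* is
$$\Omega=\{z=x+ip:\ |p|<\rho(x)\}.$$
By the argument principle, $J$ maps the right half-plane conformally onto $\Omega$ if $\beta>0$, and onto the bounded component of $\Omega$ if $\beta=0$.

Let $\nu$ be the measure $\frac\lambda2x\,dx$ on $[0,\bar E]$. Its mass is $N$.

**Lemma 2.4.** There is a continuous function $u$ on $\mathbb C$, zero off $\Omega$ and non-increasing in $|p|$, such that $\Delta u=\mathbf 1_\Omega-2\pi\nu$ and $u-\frac12(x-R)_+^2$ is non-negative and bounded. For $0\le e\le\bar E$,
$$u\ge ce^2\ \text{ on the disc }B(e,ce),\qquad\operatorname{dist}(e,\Omega^c)\asymp\mu+e.$$
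Moreover $J\le C\sigma J'$ on $[a,1]$, and $R_0+\mu\le C\bar E$.

*Proof.* Let $\mathcal S(J(\sigma))=J(-\sigma)$ be the Schwarz function; it equals $\bar z$ on the boundary. Integrate $\partial u=\frac14(\bar z-\mathcal S)$ from the boundary into the upper half of the image of $J$, and extend evenly in $p$. If $\beta=0$, put $u=\frac12(x-R)^2$ for $x>R$. Then
$$\partial_pu=-\operatorname{Im}\int\frac{s\,\omega}{s^2-\sigma^2}\,ds.$$
This is negative for $p>0$ and jumps by $-\pi\omega$ across the real axis, which gives $\Delta u$. If $\beta>0$, then $\mathcal S=2R-z+O(z^{-2})$. So in both cases $u-\frac12(x-R)_+^2$ tends to $0$ at infinity, and monotonicity shows that it is non-negative.

On a disc $B(e,r)$ with $r\le e/2$, Green's formula and $u\ge0$ give $u\ge cre-r^2/4$ on $B(e,r/2)$. Take $r$ to be a small multiple of $e$.

By Koebe's theorem, $\operatorname{dist}(J(\sigma),\Omega^c)\asymp\sigma J'(\sigma)$ for $\sigma>0$. This gives $J\le C\sigma J'$, hence $\int\omega/s\le C\bar E$. By (2.1), $\mu\le2aJ'(a)$, so $\operatorname{dist}(0,\Omega^c)\ge c\mu$. The distance from $e$ to $\Omega^c$ is thus at least $\max(ce,c\mu-e)$, and it is at most $\mu+e$. ∎

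In particular $\mu$ and $\beta\le\mu+\bar E$ are polynomially bounded.

**Definition 2.5 (Regular points).** Let $d(z)$ be the distance from $z$ to $\{-\mu,R_0,R\}$. Given $\epsilon>0$, a real $x<R$ is *regular* if $R\le\bar E/2$ or $|x-R_0|\ge\epsilon\bar E$.

**Lemma 2.6.** On $(-\mu,R_0)$ we have $\rho\ge cd$ and $|\rho'|\le C\rho/d$. If $x$ is regular and $W\le c_\epsilon\rho(x)$, then $u\ge W^2/4$ at distance $W$ from $x+i\rho(x)$ along the inner normal.

*Proof.* We have $\sigma X'=\int2s\sigma^2\omega\,(s^2+\sigma^2)^{-2}ds\le Y$ and $|\sigma Y'|\le Y$. For $\sigma\ge1$, $\sigma X'\ge R_0-X$. For $\sigma\le1$ we have $\sigma X'\ge c(X+\mu)$, because
$$X+\mu=\int\frac{\sigma^2\omega}{s(s^2+\sigma^2)}\,ds,\qquad\int_0^{\sigma/2}\frac\omega s\le C\omega(\sigma/2)\le C\int_{\sigma/2}^\sigma\frac\omega s.$$
This proves the first claim.

Next we show that $|J'(i\sigma)|\ge c_\epsilon J'(\sigma)$ at regular points. Put $B=\sigma^{-2}\int_0^{2\sigma}\omega$. Then $\operatorname{Re}J'(i\sigma)\ge cJ'(\sigma)-CB$. For bounded $\sigma$ we also have $|\operatorname{Im}J'(i\sigma)|=X'\ge cB$, since $\omega$ increases on $[0,1]$, and the bound follows.

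If $R>\bar E/2$, regularity forces $\sigma\le C_\epsilon$. If $R\le\bar E/2$, then $\beta\ge J(1)-R_0\ge\bar E/2$, and $\beta$ dominates $J'(i\sigma)$ for large $\sigma$.

Finally $Y\asymp\sigma J'(\sigma)$, and $|J''|\le CJ'(\sigma)/\sigma$ near $\pm i\sigma$. Hence $|\mathcal S''|\le C_\epsilon/\rho$ within distance $c_\epsilon\rho$ of the boundary point. At that point $u$ and $\nabla u$ vanish and the second normal derivative is $1$. Taylor's formula concludes. ∎

### 2.4 Planar correlation functions

For $0\le e\le\bar E$ and $t<R$ we define
$$\mathcal G(e)=\frac1{2(\mu+e)}\exp\Big(\frac1\pi\int_{\Omega^c\cap\{x>-\mu\}}\frac{d^2z}{|z-e|^2}\Big),\tag{2.3}$$
$$\bar\xi_e(t)=\frac12+\frac1\pi\arctan\frac{t-e}{\rho(t)},\qquad g_e(y)=\frac1\zeta\exp\int_{-\infty}^R\frac{\bar\xi_e(t)}{t-y}\,dt.$$
These will approximate $\mathbb E\Phi_{mm}^2$, $\xi_m$ and $\zeta G_{mm}$ for $E_m=e$. Formula (2.3) is an exponential transform in the sense of [GP]. We have
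$$g_e(y)^2=-\frac1{\mu+y}\exp\Big(\frac2\pi\int_{-\mu}^R\arctan\Big(\frac{t-e}{\rho(t)}\Big)\frac{dt}{t-y}\Big),\tag{2.4}$$
and the right side equals $-2\mathcal G(e)$ at $y=e$.

The arctangent has the sign of $t-e$, and it is $O(|t-e|/(\mu+e))$ by Lemma 2.4. Therefore
$$|g_e(e+iL)|^2\le2\mathcal G(e),\qquad\log\frac{g_e(y)^2}{-2\mathcal G(e)}=O\Big(\frac{|y-e|\log\Lambda}{\mu+e}\Big),\tag{2.5}$$
the latter for $|\operatorname{Im}y|\ge1/\Lambda$ and $|y-e|\le(\mu+e)/2$. Also
$$\partial_e\log\mathcal G=\frac2\pi\int_{\Omega^c}\frac{x-e}{|z-e|^4}\,d^2z=O\Big(\frac1{\mu+e}\Big).\tag{2.6}$$

## 3. Pfaffians

We use Schur's identity, valid for an even number of variables:
$$\Pi(r):=\prod_{k<l}\frac{r_l-r_k}{r_l+r_k}=\operatorname{Pf}\Big(\frac{r_l-r_k}{r_l+r_k}\Big).$$

### 3.1 The generating function of the spectral shift

Let $f_z(t)=\exp(zt-t^2/2)$ and $b=\partial_t+t$, so that $bf_z=zf_z$. Let $\mathcal V\subset L^2(-\infty,R)$ be the span of the functions $t^kf_{\kappa j}$, $0\le k<j\le\Lambda$. It has dimension $N$ and is stable under $b$. Define the antisymmetric form
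$$A(v,v')=\mathrm{p.v.}\!\iint_{\mathbb R^2}\frac{r'-r}{r'+r}\,v(R-r^2)\,v'(R-r'^2)\,dr\,dr'.$$

Fix $e=E_m$ and a real function $q\in C_c^\infty(-\infty,R)$. Put
$$\mathcal Iv(t)=f_e(t)\int_{\min(e,R)}^t\frac{v}{f_e},\qquad K=\mathcal Iq,\qquad\mathcal T=(1+K)^{-1}.$$
Here $\mathcal I$ is a bounded right inverse of $b-e$, and $K$ is a Hilbert–Schmidt Volterra operator.

**Lemma 3.1.** For any basis $(v_i)$ of $\mathcal V$,
$$\mathbb E\exp\int\xi_mq=\exp\Big(\int_{t>e}q\Big)\,\frac{\operatorname{Pf}A(\mathcal Tv_i,\mathcal Tv_j)}{\operatorname{Pf}A(v_i,v_j)}.$$

*Proof.* Let $M'$ and $E'$ be the minors with index $m$ deleted. The weight $e^{-S}$ is proportional to $\prod_kf_e(t_k)\exp\operatorname{Tr}((E'-e)M')$.

Under Haar conjugation of $M$, the minor is unitarily invariant. Its spectrum has density $(N-1)!\operatorname{Vdm}(t')/\operatorname{Vdm}(t)$ on the interlacing set [Bar], where Vdm is the Vandermonde determinant. By the Harish-Chandra–Itzykson–Zuber formula [IZ], the average of the last exponential is proportional to $\det(v'_i(t'_k)/f_e(t'_k))/\operatorname{Vdm}(t')$, where $(v'_i)$ is a basis of $(b-e)\mathcal V$. So on the interlacing set $(r,t')$ has density proportional to
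$$\Pi(r)\prod_kf_e(t_k)\,\det\big(v'_i(t'_k)/f_e(t'_k)\big).$$

With $\varrho(t)=\exp\int_t^Rq$, the observable is $\prod_k\varrho(t_k)/\varrho(t'_k)$. Integrating over $t'$ produces the determinant, at the points $t_k$, of the $N$ functions
$$\varrho f_e=\exp\Big(\int_{t>e}q\Big)\mathcal Tf_e,\qquad\varrho f_e\int_{\min(e,R)}^t\frac{v'_i}{\varrho f_e}=\mathcal T\mathcal Iv'_i.$$
The functions $f_e$ and $\mathcal Iv'_i$ form a basis of $\mathcal V$. We conclude with de Bruijn's formula
$$\int\Pi(r)\det(v_i(t_k))\,dr=N!\operatorname{Pf}A(v_i,v_j),$$
which is proved in [BW, Lemma 2.1] for this singular kernel and covers smooth functions with Gaussian decay. ∎

### 3.2 The signs of the eigenvalues

Given the moduli $|r_k|$ and the eigenvectors, the signs $\epsilon_k$ of the $r_k$ have weight proportional to $\Pi(r)$. Let $\mathbb E'$ denote this conditional expectation.

**Lemma 3.2.** If $|\zeta|/|\operatorname{Im}\zeta|\le\Lambda^C$, then $\Theta\prec1/|\operatorname{Im}\zeta|$. For all complex numbers $c_k$,
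$$\mathbb E'\Big|\sum_k\epsilon_kc_k\Big|^2\le\sqrt2\,\|c\|_1^{3/2}\|c\|_\infty^{1/2}.\tag{3.1}$$

*Proof.* Put $\mathsf a(s,s')=(s'+s)/(s'-s)$. Each entry of Schur's Pfaffian splits as
$$\frac{r'-r}{r'+r}=\mathsf a(r^2,r'^2)-\frac{2rr'}{r'^2-r^2}.$$
The first term is even in both variables, and the second is odd in both.

Let $B(\zeta)=\prod_k(\zeta-r_k)/(\zeta+r_k)$, so that $B(-\zeta)=1/B(\zeta)$. Project $\Pi(r,\zeta_1,\zeta_2)$ onto its part which is even in each $r_k$ and odd in each $\zeta_i$. The entries pairing an $r_k$ with a $\zeta_i$ drop out. At $(\zeta_1,\zeta_2)=(\zeta,\bar\zeta)$, using the global sign symmetry, we get
$$\frac{\bar\zeta-\zeta}{\bar\zeta+\zeta}\big(\mathbb E'|B|^2-1\big)=\frac{\bar\zeta+\zeta}{\bar\zeta-\zeta}\big(\mathbb E'[B/\bar B]-1\big).$$
Thus $\mathbb E'|B|^{\pm2}\le1+2(\operatorname{Re}\zeta/\operatorname{Im}\zeta)^2$, and $\log|B|\prec1$. Since $\Theta=B'/B$, Poisson's formula on the circle of radius $|\operatorname{Im}\zeta|/2$ gives the first claim.

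For the second claim fix $l$ and write $s_k=r_k^2$. Let $F(s)$ be the Pfaffian of $\mathsf a(s_j,s_k)$ with $s_l$ replaced by $s$, normalized by $F(s_l)=1$. Expanding it gives $F(s)=\sum_{k\ne l}F_k\,\mathsf a(s_k,s)$. The same projection argument gives
$$(\mathbb E'\epsilon_k\epsilon_l)^2=F_k^2\big(\mathsf a(s_k,s_l)^2-1\big).$$

At $s=s_k$, the function $F-F_k\mathsf a(s_k,\cdot)$ is a Pfaffian with two equal rows, so it vanishes. Hence the rational function $F^2-\sum_kF_k^2(\mathsf a(s_k,\cdot)^2-1)$ has no pole. Being bounded, it equals its value $F(0)^2\ge0$ at the origin. Evaluating at $s_l$ yields
$$\sum_{k\ne l}(\mathbb E'\epsilon_k\epsilon_l)^2\le1.$$
By Cauchy–Schwarz, the left side of (3.1) is at most $\sqrt2\|c\|_1\|c\|_2$. ∎

## 4. Beyond the planar sector

### 4.1 Localization in phase space

We extend functions by zero to $\mathbb R$. Let $P$ be the orthogonal projection onto $\mathcal V$, and let $Q=\mathbf 1_{t<R}-P$. The coherent states $\psi_z(t)=\pi^{-1/4}\exp(-(t-x)^2/2+ipt)$ satisfy
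$$\frac1{2\pi}\int|\psi_z\rangle\langle\psi_z|\,d^2z=1.$$

**Lemma 4.1.** For all $z\in\mathbb C$ and $v\in L^2(\mathbb R)$,
$$\|Q\psi_z\|\le\Lambda^Ce^{-u(z)/2},\qquad\|Pv\|^2\le\Lambda^C\int_{\operatorname{dist}(z,\Omega)\le2}|\langle\psi_z,v\rangle|^2d^2z.$$

*Proof.* Let $\varepsilon(z)=\sum_m\log|z-E_m|-\int\log|z-s|\,d\nu(s)$, which tends to $0$ at infinity. We compare the sum and the integral by the midpoint rule.

The cell centred at $s=\kappa j$, if it is not adjacent to $z$, contributes $O(|z-s|^{-1}+s|z-s|^{-2})$. Adjacent cells contribute at most $C(1+|z|)$. The two end corrections, of mass $1/8$ each, contribute $O(\log\Lambda)$. So $\varepsilon\le C|z|+C\log\Lambda$ everywhere, and $|\varepsilon|\le C\log\Lambda$ off the discs $B(e,ce)$ of Lemma 2.4. Therefore $U=u-\varepsilon$ satisfies
$$\Delta U=\mathbf 1_\Omega-2\pi\sum_m\delta_{E_m},\qquad U\ge\tfrac12u-C\log\Lambda,\qquad|U|\le C\log\Lambda\ \text{ off }\Omega.$$

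The Bargmann transform $\hat v(z)=\int vf_z$ is, up to a constant, unitary onto the entire functions in $L^2(e^{-x^2}d^2z)$. If $v$ is a unit vector in the range of $Q$, then $\hat v$ vanishes at the $E_m$ with multiplicity. Moreover $|\hat v|e^{-x^2/2}\le Ce^{-(x-R)_+^2/2}$. So $\log|\hat v|-x^2/2+U$ is subharmonic and bounded above in $\Omega$, and it is at most $C\log\Lambda$ on $\partial\Omega$. The maximum principle gives the first bound.

For the second bound we use Hörmander's theorem [Hör, Dem] in the following form. Let $\Psi$ be subharmonic, with $\Delta\Psi\ge2$ near the support of $F$. Then $\bar\partial F_1=F$ has a solution with $\int|F_1|^2e^{-\Psi}\le2\int|F|^2e^{-\Psi}$.

Take $\Psi=x^2-2U$ and $F=\hat v\,\bar\partial\chi$, where $\chi=\min(1,(\operatorname{dist}(z,\Omega)-1)_+)$. The entire function $\chi\hat v-F_1$ is the transform of some $v_1\in L^2$. It lies in $L^2(e^{-\Psi})$, so it vanishes at the $E_m$ with multiplicity. By Plancherel's formula on the lines $x>R$,
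$$\int|v_1(t)|^2e^{-t^2}\int_R^\infty e^{2x(t-R)}dx\,dt<\infty,$$
so $v_1=0$ for $t>R$. Thus $Pv_1=0$, and $\|Pv\|\le\|v-v_1\|$ obeys the stated bound. ∎

### 4.2 Polynomial bounds

Put $\|v\|_+=\|v\|+\|\partial_tv\|+\|tv\|$, with norms taken in $L^2(-\infty,R)$. In the variables $t,t'$, the kernel of $A$ is $2/(t-t')+O(|rr'|^{-1})$. The boundedness of the Hilbert transform and Sobolev's inequality give
$$|A(v,v')|\le\Lambda^C\big(\|v\|\,\|v\|_+\|v'\|\,\|v'\|_+\big)^{1/2}.\tag{4.1}$$

**Lemma 4.2.** On $\mathcal V$ we have $\|v\|_+\le\Lambda^C\|v\|$. The matrix $\mathsf A$ of $A$ in a real orthonormal basis of $\mathcal V$ satisfies $\|\mathsf A^{-1}\|\le\Lambda^C$.

*Proof.* By Lemma 4.1, elements of $\mathcal V$ have Gaussian tails to the left of $-\mu-2$, up to a factor $\Lambda^C$. Hence $\|tP\|\le\Lambda^C$.

Let $T=b|_{\mathcal V}$, whose eigenvalues are the $E_m$. Integration by parts shows that $T+T^*-2PtP$ is the positive form $v(R)^2$. Its trace is at most $\Lambda^C$, so
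$$2\|T\|_{HS}^2=\|T+T^*\|_{HS}^2-2\sum_mE_m^2\le\Lambda^C.$$
This proves the first claim.

Let $\varsigma$ be the least singular value of $\mathsf A$. As $\mathsf A$ is antisymmetric of even size, the corresponding singular space has dimension at least two. So has its preimage under $T$. Choose a real unit vector $v$ in this preimage such that $\mathsf v(r)=v(R-r^2)$ has integral zero. Then $|A(bv,v)|\le\varsigma\Lambda^C$.

In the variable $r$ we have $b=-\frac1{2r}\partial_r+R-r^2$. The constant $R$ contributes nothing to $A(bv,v)$. After symmetrization, the term $-r^2$ contributes $\int\mathsf v\int r^2\mathsf v=0$. Since $\mathsf v$ is even with integral zero,
$$\int\frac{r'-r}{r'+r}\mathsf v(r')\,dr'=2r\int\frac{\mathsf v(r')}{r'-r}\,dr'.$$
The derivative term therefore gives
$$-A(bv,v)=\frac12\iint_{\mathbb R^2}\frac{(\mathsf v(r)-\mathsf v(r'))^2}{(r-r')^2}\,dr\,dr'\ge\frac12\iint_{t,t'<R}\frac{(v(t)-v(t'))^2}{(t-t')^2}\,dt\,dt'.$$
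For a suitable $L=\Lambda^C$, the function $v$ has negligible norm on $(-\infty,-L)$. Restricting to $t>-L$ and $t'\in(-3L,-2L)$ bounds the last integral below by $\Lambda^{-C}$. ∎

### 4.3 The local law

Fix a small $\gamma>0$, and put $\ell=\Lambda^{-\gamma}$ and $W=\Lambda^{2\gamma}$. Constants may now depend on $\gamma$ and $\epsilon$. Our aim is to prove

**Proposition 4.3.** Let $x_0\ge-\Lambda^C$ be regular, with $d=d(x_0)\ge\Lambda^{10\gamma}$. Let $q_0$ be real and supported in $[x_0-\ell,x_0+\ell]$, with $|q_0^{(k)}|\le C_k\ell^{-k}$ for all $k$. For every index $m$, on an overwhelming event,
$$\Big|\int(\xi_m-\bar\xi_{E_m})\,q_0\Big|\le\ell\Lambda^{-\gamma}.$$

*Proof.* Put $e=E_m$ and $\rho_0=\rho(x_0)$. Let $\rho_*=\rho_0$ if $\rho_0>0$, and $\rho_*=d$ otherwise. Then $\rho_*\ge cd$, and in the second case $|x_0-e|\ge d$. We apply Lemma 3.1 to $q=\pm\tau q_0$, with $\tau=\rho_*\Lambda^{-2\gamma}$.

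*Step 1: the projection near $x_0$.* Let $\rho_\pm=\rho_0(1\pm C_1W/d)$ with $C_1$ large, and put
$$P_\pm=\frac1{2\pi}\int_{|p|\le\rho_\pm}|\psi_z\rangle\langle\psi_z|\,d^2z.$$
These are convolutions with $e^{-t^2/4}\sin(\rho_\pm t)/(\pi t)$. Let $\chi$ be the indicator function of $|t-x_0|\le W/2$.

By Lemma 2.6, $\rho=\rho_0(1+O(W/d))$ within $3W$ of $x_0$. If $\rho_0>0$, a point with $|x-x_0|\le W$ and $|p|\le\rho_-$ is therefore at distance at least $W$ from $\partial\Omega$. Move it vertically away from the real axis until this distance equals $W$. Lemmas 2.4 and 2.6 then show that $u\ge W^2/4$ at the original point. Lemma 4.1 now gives, in both cases:
$$(1-P)P_-\chi\ \text{ and }\ P(1-P_+)\chi\ \text{ are negligible.}\tag{4.2}$$

*Step 2: estimates on $K$.* The kernel of $K$ is
$$\operatorname{sgn}(t'-e)\,q(t')\exp\big(-|t'-e|\,|t-t'|-\tfrac12|t-t'|^2\big)$$
when $t'$ lies between $e$ and $t$, and it is zero otherwise. Both $(1-\chi)K$ and the truncation at $R$ are negligible. Schur's test gives $\|\partial_tK\|\le C\tau$ and $\|K\|\le C\tau/(1+|x_0-e|)$. The Fourier transform of the kernel in $t$ is $O(|q(t')|/(|p|+|t'-e|))$.

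By (4.2), $QK=Q(1-P_-)K$ up to a negligible error. Hence
$$\|QK\|\le C\tau/\rho_*\le\tfrac12,\qquad\|QK\|_{HS}^2\le C\tau^2\ell/\rho_*.\tag{4.3}$$

By (4.2) again, $\operatorname{Tr}PK=\operatorname{Tr}P_-K+\operatorname{Tr}P(P_+-P_-)K$ up to a negligible error. The last trace is $O(\tau W/d)$, because $\|K^*\psi_z\|\le C\tau e^{-c(x-x_0)^2}/|p|$. For the other trace we use, uniformly in $k\ge0$,
$$\int_0^\infty\frac{\sin\rho_-t}{\pi t}\,e^{-kt-3t^2/4}dt=\frac1\pi\arctan\frac{\rho_-}k+O(1/\rho_-).$$
Both traces vanish if $\rho_0=0$. In all cases,
$$\int_{t>e}q-\operatorname{Tr}PK=\int\bar\xi_e\,q+O(\tau W/d).\tag{4.4}$$

*Step 3: the change of volume.* Let $1+X=(1+K)(1+K^*)$, so that $\mathcal T^*\mathcal T=(1+X)^{-1}$. Jacobi's identity for complementary minors, extended by continuity to Hilbert–Schmidt operators, reads
$$\det{}_{\mathcal V}(P\mathcal T^*\mathcal TP)=\frac{\det_2(1+QXQ)}{\det_2(1+X)}\,e^{-\operatorname{Tr}PX}.$$
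The numerator is at most $1$. As $K$ is a Volterra operator, the denominator equals $\exp(-\|K\|_{HS}^2)$. Thus
$$\det{}_{\mathcal V}(P\mathcal T^*\mathcal TP)^{1/2}\le\exp\big(-\operatorname{Tr}PK+\tfrac12\|QK\|_{HS}^2\big).\tag{4.5}$$

*Step 4: the change of subspace.* By (4.2), $QqP=Q(1-P_-)qP_+P$ up to a negligible error. Let $\tilde\chi$ be a smooth cutoff of unit width, equal to $1$ on the support of $q$. A Fourier series gives
$$q=\frac1{2\pi}\sum_{k\in\mathbb Z}|\tilde\chi e^{ikt}\rangle\langle qe^{ikt}|.$$
Between $1-P_-$ and $P_+$, the terms outside $\rho_--W\le|k|\le\rho_++W$ have a negligible sum.

Moreover $QKP=Q\mathcal I\,QqP+Q\mathcal IP\,qP$. The operator $Q\mathcal IP$ has rank at most one, because $\mathcal I(b-e)\mathcal V\subset\mathcal V$. So $QK$ is negligible on a subspace $\mathcal V_1\subset\mathcal V$ of codimension at most
$$n_*=CW\rho_*/d.$$

Now $\mathcal T\mathcal V=\ker Q(1+K)$. For $v\in\mathcal V_1$, the vector $v-(1+QKQ)^{-1}QKv$ belongs to $\mathcal T\mathcal V$, and by (4.3) it is negligibly close to $v$. We can thus choose orthonormal bases of $\mathcal V$ and $\mathcal T\mathcal V$ which are negligibly close, apart from $n_*$ vectors.

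The bound $\|v\|_+\le\Lambda^C\|v\|$ extends to $\mathcal T\mathcal V$, since $v=(1+K)v-Kv$. Let $\mathsf A'$ be the matrix of $A$ on $\mathcal T\mathcal V$. By (4.1), $\mathsf A'-\mathsf A$ is the sum of a negligible matrix and a matrix of rank at most $2n_*$ and norm at most $\Lambda^C$. Lemma 4.2 then gives
$$|\operatorname{Pf}\mathsf A'|\le\Lambda^{Cn_*}|\operatorname{Pf}\mathsf A|.\tag{4.6}$$

*Step 5: conclusion.* Lemma 3.1 and (4.3)–(4.6) yield
$$\log\mathbb E\exp\Big(\pm\tau\int(\xi_m-\bar\xi_e)q_0\Big)\le C\Big(\frac{\tau W}d+\frac{\tau^2\ell}{\rho_*}+n_*\log\Lambda\Big)\le C\rho_*\Lambda^{-5\gamma}.$$
Since $\tau\ell\Lambda^{-\gamma}=\rho_*\Lambda^{-4\gamma}\ge c\Lambda^{6\gamma}$, Markov's inequality concludes. ∎

**Corollary 4.4.** On an overwhelming event,
$$\zeta G_{mm}(y)=(1+o(1))\,g_{E_m}(y),$$
uniformly in $m$ and in the $y$ such that $|y|\le\Lambda^C$, $\operatorname{Re}y\le\bar E/3$, $|\operatorname{Im}y|\ge\ell$ and $d(y)\ge\Lambda^{11\gamma}$.

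*Proof.* Insert in (1.1) a partition of unity at scale $\ell$. The pieces covered by Proposition 4.3 give an error $O(\Lambda^{-\gamma}\log\Lambda)$. Since $|\xi_m-\bar\xi_{E_m}|\le1$, the pieces with $d<\Lambda^{10\gamma}$ give $O(\Lambda^{-\gamma})$, and the non-regular ones give $O(\epsilon)$. Take a union bound over a grid of values of $y$, and let $\epsilon$ tend slowly to zero. ∎

## 5. Gaussian limits

In this section $0\le e\le\bar E/4$, $\mu+e\ge c$ and $\Gamma=\mathcal G(e)^{1/2}$. Unless otherwise stated, matrix indices have energies $e+O(1)$. By (2.3), $\Gamma\ge\Lambda^{-C}$, so exceptional events may be ignored in moments.

### 5.1 A priori bounds

**Lemma 5.1.** For $L\ge1$,
$$(|R-e|+L)^{1/2}\sum_{|t_k-e|\le L}w_{mk}\prec L\Gamma.\tag{5.1}$$
If $\operatorname{Re}y=e+O(1)$ and $\eta=|\operatorname{Im}y|\in[1,\Lambda]$, then
$$(G_\pm)_{mn}\prec\Gamma,\qquad\Phi_{mn}\prec\Gamma,\qquad\Theta G_{mn}\prec\Gamma/\eta,\qquad\|H_{mn}\|_{L^2}\prec\Gamma/\eta.$$
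If moreover $E_m\ne E_n$, then $\|\zeta G_{mn}\|_{L^2}\prec\Gamma/\sqrt\eta$.

*Proof.* The left side of (5.1) is at most $CL|\zeta G_{mm}|$, evaluated at $y=E_m+iL$. For $L\ge\Lambda^{11\gamma}$, use Corollary 4.4 with (2.5) and (2.6). Smaller values of $L$ follow by monotonicity, since $\gamma$ is arbitrary.

We have $|\zeta\mp r_k|^{-1}\le(|\zeta|+|r_k|)/|t_k-y|$. Summing (5.1) over $O(\log\Lambda)$ dyadic scales and using Cauchy–Schwarz bounds $G_\pm$. Since $|\operatorname{Im}\zeta|\ge\eta/(2|\zeta|)$, Lemma 3.2 bounds $\Theta G$.

Next apply (1.2) at $y=\bar e+i$ to $F=\Phi_{mn}^{k-1}\Phi_{nm}^k$. With $X=\|\Phi_{mn}\|_{L^{2k}}$, we get
$$X^{2k}\le\Lambda^{o(1)}(\Gamma X^{2k-1}+\Gamma^2X^{2k-2}),$$
so $\Phi_{mn}\prec\Gamma$.

Let $G'_\pm$ be the resolvents at $\bar\zeta$. An entry of $\mathcal D_{mn}G'_\pm$ is, up to sign, the product of an entry of $G'_\pm G_+$ and an entry of $G_-G'_\pm$. The resolvent identity produces the denominator $(\zeta-\bar\zeta)(\zeta+\bar\zeta)$, of modulus $2\eta$. So this entry is $\prec\Gamma^2/\eta$.

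Taking $F=\overline{H_{mn}}$ in (1.2) now gives
$$\eta\|H_{mn}\|_{L^2}^2\le\Lambda^{o(1)}\big(\Gamma\|H_{mn}\|_{L^2}+\Gamma^2/\eta\big).$$
Taking $F=\overline{\zeta G_{mn}}$ in (1.3) gives the last claim. ∎

### 5.2 The planar covariance is exact

**Theorem 5.2.** Let $\lambda>0$ and $\delta>0$. Consider any sequence of counterterms $R$ with attached planar solutions, and any energies $e\in[0,\bar E/4]$ with $\mu+e\ge\Lambda^\delta$. Take a principal block of $\Phi$, of fixed size, whose indices have energies $e+O(1)$. After division by $\mathcal G(e)^{1/2}$, this block converges in all moments to a GUE matrix with entries of variance one.

*Proof.* Passing to a subsequence and decreasing $\delta$, we may assume that one of two cases holds.

- **(a)** $|R-e|\ge\Lambda^\delta$. We take $\gamma=\delta/30$ and $\eta=\Lambda^{\gamma/4}$.
- **(b)** $|R-e|\le\Lambda^{o(1)}$. We take $\gamma=10^{-4}$ and $\eta=\Lambda^{1/100}$.

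In case (b) we have $\mu+e\asymp\Lambda$. The upper bound follows from Lemma 2.4. For the lower bound use (2.2): either $a\ge\frac12$ and $\mu\ge\bar E$, or $a<\frac12$ and $\int\omega/s\ge c\bar E$ by concavity of $J$.

*Step 1: the Stein kernel.* Let $y=\bar e\pm i\eta$. By Corollary 4.4, (2.5) and (2.6), the diagonal entries of $\zeta G$ equal a common square root of $-2\Gamma^2$, up to $o(\Gamma)$, on an overwhelming event. Off-diagonal entries within one level are then $o(\Gamma)$, by unitary invariance in that level and polarization.

By Lemma 5.1, the other off-diagonal entries of $\zeta G$, and all entries of $H$, are smaller than $\Gamma$ by a power of $\Lambda$ in $L^2$. Thus
$$\mathcal D_{mn}\Phi_{m'n'}=-2\Gamma^2\big(\delta_{m'n}\delta_{mn'}+o(1)\big),\tag{5.2}$$
up to such power-small terms.

Averaging (1.2) over the two values of $y$ replaces $(\bar e-y)H$ by $2\Xi$, where
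$$\Xi=\frac{\eta^2\Phi}{(M-\bar e)^2+\eta^2}.$$

*Step 2: $\Xi$ is small.* Write $\Xi_{mn}=\sum_k\epsilon_kc_k$, with $c_k$ independent of the signs. By (5.1), $\|c\|_1\prec\eta\Gamma$, and the coefficients with $|t_k-e|\ge\eta^6$ are $\prec\eta^{-4}\Gamma$. We claim that
$$\Big\|\max_{|t_k-e|\le\eta^6}|r_k|w_{mk}\Big\|_{L^2}\prec\eta^{-4}\Gamma.\tag{5.3}$$
Granting this, (3.1) gives $\|\Xi_{mn}\|_{L^2}\prec\eta^{-1/4}\Gamma$.

In case (a), $|r_k|w_{mk}\le\ell\,|\zeta G_{mm}|$ at $y=t_k+i\ell$. By Corollary 4.4 and (2.5), this is at most $C\ell\Gamma=C\eta^{-4}\Gamma$.

In case (b) we use the high density of eigenvalues near $R$. Put $L=2\eta^6$ and $\chi_l=L/(r_l^2+L)$. Apply Corollary 4.4 at $y=R+iL$ to the indices with energies in $[e,e+\Lambda^{0.9}]$, of which there are at least $c\Lambda^{1.8}$. For each of them, (2.5) and (2.6) give $\operatorname{Im}G_{nn}\ge c\Gamma/\sqrt L$. Since $\Gamma\ge c\Lambda^{-1/2}$, on an overwhelming event
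$$\sum_l\chi_l^2\ge cL\operatorname{Im}\operatorname{Tr}G(R+iL)\ge c\Lambda^{1.3}.$$

Conditionally on the eigenvalues, we have for $k\ne l$
$$\mathbb E\,w_{mk}^2\le C(1+\bar E|t_k-t_l|)\,\mathbb E\,w_{mk}w_{ml}.\tag{5.4}$$
To see this, condition also on all eigenvectors other than $k$ and $l$. The direction of the $k$-th is then a point of a two-sphere. Its log-density is linear, with slope at most $k_0=\bar E|t_k-t_l|$. Moreover $w_{ml}/w_{mk}=\tan^2(\vartheta/2)$, where $\vartheta$ is the angle to a fixed point.

Put $\vartheta_0=(1+k_0)^{-1/2}/10$. Outside the cap $\vartheta<\vartheta_0$, the inequality (5.4) holds pointwise. The Hessian of the log-density is bounded by $k_0$, so the probability of the cap is at most a constant times that of the annulus $\vartheta_0\le\vartheta\le3\vartheta_0$. This proves (5.4).

Multiply (5.4) by $\chi_l/(1+\bar E|t_k-t_l|)$, which is at least $c\chi_l^2/(\Lambda L)$ when $r_k^2\le L$, and sum. With (5.1) we obtain
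$$\frac{\Lambda^{0.3}}L\,\mathbb E\sum_{r_k^2\le L}w_{mk}^2\le C\,\mathbb E\Big(\sum_l\chi_lw_{ml}\Big)^2\prec L\Gamma^2.$$
As $L^3\Lambda^{-0.3}=8\eta^{-12}$, this proves (5.3).

*Step 3: Wick's recursion.* Let $\hat\Phi=\Phi/\Gamma$, and let $F$ be a monomial of odd degree in the entries of the block. By (1.2), (5.2), Step 2 and Lemma 5.1,
$$\mathbb E[\hat\Phi_{mn}F]=\mathbb E\frac{\partial F}{\partial\hat\Phi_{nm}}+o(1)\big(1+\mathbb E|\nabla F|\big).$$
By induction on the degree, the even moments are bounded and converge to those of the GUE. The odd moments vanish by symmetry. ∎

## 6. Ultraviolet behaviour

Let $C_\Lambda(j)=\mathbb E\Phi_{mm}^2$ for $|m|=j$.

### 6.1 Triviality

**Theorem 6.1.** Let $\lambda>1/\pi$. For every sequence of counterterms with $|R|\le\Lambda^{C_0}$, all joint moments of the entries of $\Phi/C_\Lambda(1)^{1/2}$ converge to those of the infinite GUE. Consequently, whatever the dependence of $Z$ and $V$ on the cutoff, every limit in law of $\varphi$ is a white noise on $\mathbb R^4$, possibly zero.

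*Proof.* By Lemma 2.2 and (2.2), every $R$ has an attached solution with $\mu\ge a_c\bar E$. Apply Theorem 5.2 with $e=0$. The field $\varphi$ is a deterministic multiple of $\Phi$, and the GUE is white noise written in the matrix basis. ∎

### 6.2 The Landau scale

For $\lambda>1/\pi$, let $j_\Lambda(R)$ be the first level at which $C_\Lambda(j)\le\frac12C_\Lambda(1)$, with $j_\Lambda=\infty$ if there is none. For a free field this level is proportional to the squared mass. The Landau scale is
$$\mathcal L_\Lambda(\lambda)=\sup_{|R|\le\Lambda^{C_0}}\frac\Lambda{j_\Lambda(R)}.$$

**Theorem 6.2.** As $\lambda\downarrow1/\pi$, both $\liminf_\Lambda\log\mathcal L_\Lambda$ and $\limsup_\Lambda\log\mathcal L_\Lambda$ are asymptotic to
$$\frac{\pi^2}{\sqrt{8(\pi\lambda-1)}}.$$

*Proof.* Theorem 5.2 holds along arbitrary sequences. Hence $C_\Lambda(j)/\mathcal G(\kappa j)\to1$ uniformly in $R$ and in $j\le\Lambda/4$.

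By (2.6), $\mathcal G(e)\ge\frac34\mathcal G(0)$ for $e\le c\mu$. Conversely, the integral in (2.3) exceeds its value at $e=0$ by at most a constant. Indeed, the region $|z|\le2e$ contributes $O(1)$ by Lemma 2.4, and elsewhere the two integrands differ by $O(e|z|^{-3})$. So $\mathcal G(e)\le C\mu\,\mathcal G(0)/(\mu+e)$.

For $\lambda$ near $1/\pi$ and $\Lambda$ large, $\mathcal L_\Lambda$ is therefore comparable to $\sup_{a\ge a_c}\bar E/\mu$. By Lemma 2.3 this is $a_c^{-1/2+o(1)}$, and Lemma 2.2 concludes. ∎

### 6.3 The anomalous dimension

For $0<\lambda\le1/\pi$, Lemmas 2.2 and 2.3 together with (2.2) provide a planar solution of any prescribed mass $\mu>0$.

**Theorem 6.3.** Let $0<\lambda\le1/\pi$ and $\alpha=\arcsin(\pi\lambda)/\pi$. Fix $V$ and $\mu>0$, and let $R$ be the counterterm of a planar solution of mass $\mu$.

1. For fixed $m,n$, we have $\mathbb E|\Phi_{mn}|^2=\Lambda^{\alpha+o(1)}$. Hence a finite non-zero two-point function for $\varphi$ requires $Z=\Lambda^{\alpha+o(1)}$.
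2. If $\Lambda^\delta\le j\ll\Lambda$ and $j'/j\to k\in(0,\infty)$, then $C_\Lambda(j')/C_\Lambda(j)\to k^{-1-\alpha}$.

*Proof.* By Lemma 2.3, $\arg J(i\sigma)\to\frac\pi2(1-\alpha)$ for $a\ll\sigma\ll1$. So at all scales between $\mu$ and $\bar E$, the domain $\Omega$ converges to the sector of half-angle $\frac\pi2(1-\alpha)$, and $R\asymp\Lambda$.

The complement of this sector has angle $\pi(1+\alpha)$. Dominated convergence in (2.6) gives $e\,\partial_e\log\mathcal G\to-1-\alpha$ for $\mu\ll e\ll\bar E$. With Theorem 5.2, this proves the second claim.

In the same range, $\frac2\pi\arctan(t/\rho(t))\to\alpha$. For bounded $e$ and $\eta=\Lambda^\epsilon$, formulas (2.3) and (2.4) therefore give
$$\Gamma^2=\Lambda^{\alpha+o(1)},\qquad|g_e(\bar e+i\eta)|^2=\Gamma^2\eta^{-1-\alpha}\Lambda^{o(1)}.$$
Lemma 5.1 gives the upper bound in the first claim.

For the lower bound, take $F=\Phi_{nm}$ and $y=\bar e+i\eta$ in (1.2). By Lemma 5.1, the left side has modulus at most $\Lambda^{o(1)}\Gamma\|\Phi_{mn}\|_{L^2}$. The right side is
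$$\mathbb E\big[(\zeta G+\tfrac12H)_{nn}(\zeta G-\tfrac12H)_{mm}\big].$$
The entries of $H$ are $\prec\Gamma/\eta$ in $L^2$, and $\alpha\le\frac12$, so the terms containing $H$ are of lower order. By Corollary 4.4, the right side has modulus $\Gamma^2\eta^{-1-\alpha}\Lambda^{o(1)}$. Thus $\|\Phi_{mn}\|_{L^2}\ge\Gamma\Lambda^{-2\epsilon}$ for large $\Lambda$, and $\epsilon$ is arbitrary. ∎

## References

- [ADC] M. Aizenman, H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. of Math. 194 (2021).
- [AHM] Y. Ameur, H. Hedenmalm, N. Makarov, *Berezin transform in polynomial Bergman spaces*, Comm. Pure Appl. Math. 63 (2010).
- [Bar] Yu. Baryshnikov, *GUEs and queues*, Probab. Theory Related Fields 119 (2001).
- [BW] G. Borot, R. Wulkenhaar, *A note on BKP for the Kontsevich matrix model with arbitrary potential*, SIGMA 20 (2024), 050.
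- [CD] G. Choquet, J. Deny, *Sur l'équation de convolution $\mu=\mu*\sigma$*, C. R. Acad. Sci. Paris 250 (1960).
- [Dem] J.-P. Demailly, *Complex Analytic and Differential Geometry*, Chapter VIII.
- [DGMR] M. Disertori, R. Gurau, J. Magnen, V. Rivasseau, *Vanishing of beta function of non commutative $\Phi^4_4$ theory to all orders*, Phys. Lett. B 649 (2007).
- [GHW19] H. Grosse, A. Hock, R. Wulkenhaar, *Solution of all quartic matrix models*, arXiv:1906.04600.
- [GHW20] H. Grosse, A. Hock, R. Wulkenhaar, *Solution of the self-dual $\Phi^4$ QFT-model on four-dimensional Moyal space*, JHEP 01 (2020), 081.
- [GP] B. Gustafsson, M. Putinar, *An exponential transform and regularity of free boundaries in two dimensions*, Ann. Scuola Norm. Sup. Pisa 26 (1998).
- [GW05] H. Grosse, R. Wulkenhaar, *Renormalisation of $\phi^4$-theory on noncommutative $\mathbb R^4$ in the matrix base*, Comm. Math. Phys. 256 (2005).
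- [GW14] H. Grosse, R. Wulkenhaar, *Self-dual noncommutative $\phi^4$-theory in four dimensions is a non-perturbatively solvable and non-trivial quantum field theory*, Comm. Math. Phys. 329 (2014).
- [HLW] A. Hock, J. Lindner, R. Wulkenhaar, *Universal $x$-$y$ duality in equivariant topological recursion and quartic Kontsevich model*, arXiv:2611.08018.
- [Hör] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).
- [IZ] C. Itzykson, J.-B. Zuber, *The planar approximation II*, J. Math. Phys. 21 (1980).
- [KLSS] D. Kaplan, J.-W. Lee, D. Son, M. Stephanov, *Conformality lost*, Phys. Rev. D 80 (2009).
- [RVT] V. Rivasseau, F. Vignes-Tourneret, *Can we make sense out of "Tensor Field Theory"?*, arXiv:2101.04970.
- [SWW] C. Song, H. Weber, R. Wulkenhaar, *Stochastic quantization of $\lambda\phi^4_2$-theory in 2-d Moyal space*, arXiv:2502.02355.
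- [Wan] Z. Wang, *Constructive renormalization of the 2-dimensional Grosse–Wulkenhaar model*, Ann. Henri Poincaré 19 (2018).
- [Wid] H. Widom, *Extreme eigenvalues of translation kernels*, Trans. Amer. Math. Soc. 100 (1961).
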